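\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}
\setlist[enumerate]{topsep=4pt,itemsep=2pt,parsep=0pt,leftmargin=2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Hom}{\operatorname{Hom}}
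\title[Meromorphic approximation and rational connectedness]{Meromorphic approximation of maps\\ to rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a projective manifold $Y$ is rationally connected if and only if Runge's theorem with poles holds for maps to $Y$ from Stein manifolds of all dimensions: on a meromorphically convex compact set, every holomorphic map homotopic to a global meromorphic map is a uniform limit of global meromorphic maps.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Runge's theorem with poles}
Let $X$ be a connected Stein manifold. A nonempty compact set $K\subset X$ is \emph{meromorphically convex} if each point of $X\setminus K$ is a zero of a function $h\in\OO(X)$ having no zero on $K$. In $\CC^n$ these are the rationally convex sets. On an open Riemann surface the condition always holds. By the Oka--Weil theorem, a function holomorphic near such a set is a uniform limit on $K$ of meromorphic functions on $X$. For maps to $\PP^1$ there is already a topological obstruction, see Hirschowitz \cite{Hir}.

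Let $Y$ be a connected complex projective manifold. We say that a meromorphic map $X\dashrightarrow Y$ is \emph{regular on $K$} if its indeterminacy locus is disjoint from $K$. A holomorphic map $f$ from a neighborhood of $K$ to $Y$ will be called \emph{approximable} if it is a uniform limit on $K$ of meromorphic maps $X\dashrightarrow Y$ regular on $K$. Close maps are homotopic, so an approximable map satisfies the following condition:
\begin{equation}\label{eq:H}
 f|_K\text{ is homotopic to }F|_K\text{ for some meromorphic }F:X\dashrightarrow Y\text{ regular on }K.
\end{equation}
The problem is to find the manifolds $Y$ for which \eqref{eq:H} is also sufficient.

Approximation of maps from Riemann surfaces to manifolds with many rational curves was studied by Gournay \cite{Gou}, Benoist--Wittenberg \cite{BW}, and Du--Guo--Xie \cite{DGX}. Kusakabe and Miyazaki \cite{KM} obtained meromorphic approximation theorems for projective targets which are algebraically elliptic in the sense of Gromov \cite{Gro}. They also consider a birational version of this property, rational ellipticity. Both properties imply unirationality, and it is unknown whether unirationality implies either of them, see \cite[Section~7]{KM}. In particular, neither is known for a general quartic threefold.

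An, Du, Guo, Wang, and Xie proved that all rationally connected projective manifolds are Oka \cite[Theorem~1.10]{ADGWX}. The Oka principle then provides approximation on holomorphically convex sets. It does not provide approximation on meromorphically convex sets. For instance, an elliptic curve $\CC/\Lambda$ is Oka, but the map $z\mapsto z^{-1}\bmod\Lambda$ is not approximable on the unit circle.

\subsection{The main theorem}
We solve the problem for all projective targets and for sources of every dimension.

\begin{theorem}\label{thm:main}
For a connected complex projective manifold $Y$, the following are equivalent.
\begin{enumerate}
\item The manifold $Y$ is rationally connected.
\item For every connected Stein manifold $X$ and every meromorphically convex compact set $K\subset X$, each holomorphic map from a neighborhood of $K$ to $Y$ satisfying \eqref{eq:H} is approximable.
\item For $1\le n\le\dim Y$, each null-homotopic holomorphic map to $Y$ from a neighborhood of
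\[
 K_n=\{z\in\CC^n:1\le|z_1|\le2,\ |z_2|\le1,\ldots,|z_n|\le1\}
\]
is approximable by meromorphic maps of $\CC^n$.
\end{enumerate}
\end{theorem}

Thus (2) holds for every Fano manifold and for every smooth projective unirational variety, see \cite[Chapters~IV and~V]{Kol}. In the next two cases the homotopy condition can be stated without reference to meromorphic maps.

\begin{corollary}\label{cor:main}
Let $Y$ be rationally connected, let $X$ and $K$ be as in Theorem~\ref{thm:main}(2), and let $f$ be a holomorphic map from a neighborhood of $K$ to $Y$.
\begin{enumerate}
\item If $f|_K$ extends to a continuous map $X\to Y$, then $f$ is approximable.
\item Suppose that $\dim X=2$ and that $H_2(Y,\ZZ)$ is torsion free. Then $f$ is approximable if and only if $f^*H^2(Y,\ZZ)$ lies in the image of $H^2(X,\ZZ)\to\check H^2(K,\ZZ)$.
\end{enumerate}
\end{corollary}

The sets $K_n$ are meromorphically convex, so (2) implies (3) in Theorem~\ref{thm:main}. The implication $(3)\Rightarrow(1)$ is Proposition~\ref{prop:converse}. Sections~\ref{sec:cone}--\ref{sec:construction} are devoted to $(1)\Rightarrow(2)$. We replace meromorphic maps to $Y$ by holomorphic maps to an affine cone $V$ over $Y$. On a bounded part of $V$ we construct holomorphic sprays which are polynomial in the parameter and whose velocities span the tangent space at every point other than the vertex (Theorem~\ref{thm:sprays}). A meromorphic function can be substituted for the parameter of such a spray. After gluing, this produces the required poles over a compact part of the source. To pass from there to the whole source, we factor the resulting map through an auxiliary Oka manifold (Proposition~\ref{prop:extension}).

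Several tools are adapted from earlier work. Theorem~\ref{thm:sprays} is an analytic counterpart of Koll\'ar's smoothing of combs with conjugate teeth over large fields \cite{KolLocal}; here the conjugate teeth are allowed to degenerate. Rescaling a spray to extend it across a hypersurface goes back to Gromov \cite{Gro}. Lemma~\ref{lem:chart} is a form of Tougeron's implicit function theorem \cite{Tou}, and Lemma~\ref{lem:splitting} is an elementary case of the splitting used for gluing sprays in \cite[Chapter~5]{For}.

\begin{remark}
For $X=\CC^n$, the theorem does not assert that the approximating maps can be chosen rational. That assertion, applied to a local parametrization of $Y$, would imply that $Y$ is unirational.
\end{remark}

\noindent{\bf AI disclosure.} This paper was written by an AI system. Its proofs have not been independently refereed.

\section{Holomorphic maps to the affine cone}\label{sec:cone}
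\subsection{Two theorems on Oka manifolds}
For the definition of an Oka manifold we refer to \cite[Chapter~5]{For}. The manifolds $\CC^n$ and $\CC^*$ are Oka, and so is the total space of a holomorphic fiber bundle with Oka base and Oka fiber \cite[Section~5.6]{For}. We use two results from the preprint \cite{ADGWX}.

\begin{theorem}[{\cite[Theorems~1.9 and~1.10]{ADGWX}}]\label{thm:ADGWX}\leavevmode
\begin{enumerate}
\item Let $W$ be a connected complex manifold and $A\subset W$ a proper closed analytic subset. If $W\setminus A$ is Oka, then $W$ is Oka.
\item Every rationally connected projective manifold is Oka.
\end{enumerate}
\end{theorem}

We also need the following case of the Oka principle for stratified bundles.

\begin{theorem}[{\cite{ForStrat}, \cite[Theorem~5.4.4]{For}}]\label{thm:Oka}
Let $\pi:Z\to X$ be a holomorphic submersion onto a Stein manifold, and let $H\subset X$ be a closed analytic subset, possibly empty. Suppose that $\pi$ is a holomorphic fiber bundle with Oka fibers over $X\setminus H$ and over $H$. Let $L\subset X$ be compact and $\OO(X)$-convex, and let $X'\subset X$ be a closed complex submanifold. Then every continuous section which is holomorphic near $L$ and along $X'$ is homotopic to a holomorphic section which agrees with it on $X'$ and is arbitrarily close to it on $L$.
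\end{theorem}

\subsection{Perturbing a point of the cone}
{\bf Convention.} Through Section~\ref{sec:construction}, the manifold $Y$ is rationally connected. Except in Subsection~\ref{ss:proof}, where we reduce to this case, it has positive dimension and is given as a projectively normal proper subvariety of $\PP^{N-1}$ lying in no hyperplane. Its affine cone $V\subset\CC^N$ is normal and irreducible. We put
\[
 d=\dim V,\qquad V^\circ=V\setminus\{0\},\qquad V_r=\{\xi\in V:|\xi|<r\}.
\]
The manifold $V^\circ$ is a $\CC^*$-bundle over $Y$, hence is Oka.

\begin{notation}\label{nota:chart}
A \emph{chart} consists of a splitting $\xi=(y,z)\in\CC^d\times\CC^{N-d}$ of the coordinates and a tuple $P=(P_1,\ldots,P_{N-d})$ of homogeneous polynomials vanishing on $V$, such that
\[
 \sigma=\det(\partial P/\partial z)
\]
is not identically zero on $V$. The polynomial $\sigma$ is homogeneous of some degree $l\ge1$. We write $v_y$ for the $y$-component of $v\in\CC^N$. Let $\varepsilon_1,\ldots,\varepsilon_d$ be the standard basis of $\CC^d$, and put
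\[
 A=\adj(\partial P/\partial z)\,\partial P/\partial y,\qquad
 \partial_j=(\sigma\varepsilon_j,-A\varepsilon_j).
\]
\end{notation}

By the Jacobian criterion, finitely many sets $V\cap\{\sigma\ne0\}$ cover $V^\circ$. Each of them is open and closed in the $d$-dimensional manifold $\{P=0,\ \sigma\ne0\}$. At its points, a tangent vector to $V$ is determined by its $y$-component. The polynomial fields $\partial_j$ are tangent to $V^\circ$ and form a basis of the tangent space where $\sigma\ne0$.

For $\xi\in V$ and $k\ge2$, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
 \adj(\partial P/\partial z)\,P\bigl(\xi+(\sigma^{k+1}u,\sigma^k\gamma)\bigr)
 =\sigma^{k+1}E_k(\xi,u,\gamma),\qquad E_k=\gamma+Au+\sigma^{k-1}Q_k.
\end{equation}
Here $\sigma$, $A$, and $\partial P/\partial z$ are evaluated at $\xi$, and $Q_k$ is a polynomial map of order at least two in $(u,\gamma)$.

Below, \emph{small} means smaller than a positive constant depending only on the chart and on the bounded sets under consideration.

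\begin{lemma}\label{lem:chart}
Fix a chart and $r>0$. There are $\eta>0$ and bounded holomorphic maps $\gamma,\kappa$ on $V_r\times\{u\in\CC^d:|u|<\eta\}$, with $\gamma(\xi,0)=0$, for which
\[
 e(\xi,u)=\xi+\bigl(\sigma(\xi)^3u,\ \sigma(\xi)^2\gamma(\xi,u)\bigr)
\]
has the following properties.
\begin{enumerate}
\item It takes values in $V$, and $\sigma(e(\xi,u))=\sigma(\xi)\kappa(\xi,u)$ with $\kappa$ nowhere zero. In particular, $e(\xi,u)\ne0$ for $\xi\ne0$. Moreover, $(\partial e/\partial u_j)(\xi,0)=\sigma(\xi)^2\partial_j(\xi)$.
\item If $u,\gamma'$ are small and $\xi+(\sigma(\xi)^3u,\sigma(\xi)^2\gamma')\in V$, then this point equals $e(\xi,u)$.
\item For small $a,u$ and for $\lambda$ in a compact subset of $\CC^*$,
\[
 e(e(\xi,a),u)=e\bigl(\xi,a+\kappa(\xi,a)^3u\bigr),\qquad
 \lambda e(\xi,u)=e(\lambda\xi,\lambda^{1-3l}u).
\]
\end{enumerate}
The germ of $e$ along $u=0$ does not depend on $r$.
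\end{lemma}
\begin{proof}
At $u=\gamma=0$ we have $E_2=0$ and $\partial E_2/\partial\gamma=I$. The implicit function theorem, applied along the compact set $\overline V_r$, gives a unique small solution $\gamma(\xi,u)=-Au+O(|u|^2)$ of $E_2=0$. This proves the last assertion and the formula for the derivative. The difference $\sigma(e)-\sigma(\xi)$ is the product of $\sigma(\xi)^2$ and a holomorphic function vanishing at $u=0$. This defines $\kappa$, which has no zero when $\eta$ is small.

If $\sigma(\xi)=0$, then $e(\xi,u)=\xi$, and (1) and (2) are clear. If $\sigma(\xi)\ne0$, then by \eqref{eq:Taylor} the image of $e(\xi,\cdot)$ is a connected subset of $\{P=0,\ \sigma\ne0\}$ containing $\xi$. Hence it lies in $V$. In this case the hypothesis of (2) implies $E_2(\xi,u,\gamma')=0$, so $\gamma'=\gamma(\xi,u)$. Each identity in (3) follows by applying (2) to its left side.
\end{proof}

\subsection{Gluing along an annulus}
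All our gluing arguments reduce to one lemma.

\begin{lemma}\label{lem:splitting}
Given $0<r_1<r_2$ and $\eta>0$, there are $\epsilon,M>0$ with the following property. Let $T$ be a reduced complex space, and let
\[
 c:T\times\{r_1<|\zeta|<r_2\}\times\{a\in\CC^d:|a|<\eta\}\longrightarrow\CC^d
\]
be holomorphic with $\sup|c|<\epsilon$. Then there are holomorphic maps $a$ on $T\times\{|\zeta|<r_2\}$ and $b$ on $T\times\{r_1<|\zeta|\le\infty\}$, bounded by $M\sup|c|<\eta$, such that $b(x,\infty)=0$ and
\[
 b(x,\zeta)=a(x,\zeta)+c\bigl(x,\zeta,a(x,\zeta)\bigr)\qquad(r_1<|\zeta|<r_2).
\]
\end{lemma}
\begin{proof}
A bounded holomorphic map $c$ on the annulus is the sum $c^++c^-$ of the nonnegative and negative parts of its Laurent series. Cauchy's formula on the middle circle bounds $c^+$ near the inner boundary and $c^-$ near the outer boundary. Since their sum is $c$, the maximum principle bounds both by $M\sup|c|$ on their domains, with $M$ depending only on $r_1,r_2$.

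We take $\epsilon=\eta/(4M)$. By Cauchy's estimate, $c$ has Lipschitz constant at most $2\epsilon/\eta$ in the variable $a$ on $|a|\le\eta/2$. Thus $a\mapsto-c(x,\zeta,a)^+$ is a contraction of the set of holomorphic maps on $T\times\{|\zeta|<r_2\}$ bounded by $\eta/2$. We let $a$ be its fixed point and put $b=c(x,\zeta,a)^-$.
\end{proof}

\subsection{Dividing a homotopy into small steps}
Let $U\subset V$ be open. A \emph{local spray} on $U$ is a holomorphic map $S$ from a neighborhood of $U\times\{0\}$ in $U\times\CC$ to $V$, with $S(\xi,0)=\xi$. Its \emph{velocity} is $\vartheta=\partial_\tau S(\cdot,0)$. The next lemma is Euler's method for differential equations.

\begin{lemma}\label{lem:Euler}
Let $S_1,\ldots,S_m$ be local sprays on $U$ with velocities $\vartheta_i$. Let $E$ be a compact subset of a complex manifold, and let $\Phi(x,t)$ be a holomorphic map from a neighborhood of $E\times[0,1]$ to $U$ such that
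\[
 \partial_t\Phi=\sum_{i=1}^mv_i\,\vartheta_i(\Phi)
\]
with holomorphic coefficients $v_i(x,t)$. Starting from $g=\Phi(\cdot,0)$, perform the substitutions
\[
 g\longmapsto S_i\bigl(g,\tfrac1n v_i(\cdot,\tfrac jn)\bigr)\qquad(0\le j<n,\ 1\le i\le m)
\]
in the lexicographic order of $(j,i)$. For large $n$, all the intermediate maps are defined on $E$ and take values in any prescribed neighborhood of $\Phi(E\times[0,1])$. The final map tends to $\Phi(\cdot,1)$ uniformly on $E$.
\end{lemma}
\begin{proof}
Holomorphic functions on $U$ extend locally to $\CC^N$, so they are Lipschitz on compact sets. On a compact neighborhood of $\Phi(E\times[0,1])$, the $m$ substitutions with a given $j$ send $g$ to
\[
 g+\frac1n\sum_iv_i(\cdot,j/n)\vartheta_i(g)+O(n^{-2}).
\]
If $\delta_j$ is the distance from $\Phi(\cdot,j/n)$ before these substitutions, then $\delta_0=0$ and $\delta_{j+1}\le(1+C/n)\delta_j+C/n^2$ for a constant $C$. By induction, $\delta_j=O(1/n)$ uniformly in $j$, and the maps never leave the chosen neighborhood.
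\end{proof}

\section{Factoring a map through an Oka manifold}\label{sec:factoring}
The maps to $V$ considered below may pass through the vertex, so Theorem~\ref{thm:Oka} does not apply to them directly. We shall lift them to smooth manifolds. The first construction is an analytic version of an affine modification, cf.\ \cite{KZ}.

\subsection{A modification along a graph}
\begin{notation}\label{nota:Z}
Let $T$ be a connected complex manifold and $G:T\to V$ a holomorphic map. We fix $k\ge2$ and a chart for which $\varphi=\sigma\circ G$ is not identically zero. Put $H=\{\varphi=0\}$ and
\[
 q(x,u,\gamma)=G(x)+\bigl(\varphi(x)^{k+1}u,\ \varphi(x)^k\gamma\bigr).
\]
We denote by $Z_k(G)\subset T\times\CC^N$ the set of triples $(x,u,\gamma)$ such that $E_k(G(x),u,\gamma)=0$ and, if $x\notin H$, also $q(x,u,\gamma)\in V^\circ$. Let $\pi$ be its projection to $T$.
\end{notation}

\begin{lemma}\label{lem:Z}
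The set $Z_k(G)$ is a connected complex manifold, and $\pi$ is a submersion. The map $(\pi,q)$ identifies $\pi^{-1}(T\setminus H)$ with $(T\setminus H)\times V^\circ$, and $\pi^{-1}(H)\simeq H\times\CC^d$. The zero section lies in $Z_k(G)$, and its composite with $q:Z_k(G)\to V$ is $G$.
\end{lemma}
\begin{proof}
For $x\notin H$, the map $q(x,\cdot,\cdot)$ is an affine automorphism of $\CC^N$, and $q\in V$ implies $E_k=0$ by \eqref{eq:Taylor}. This proves the assertions over $T\setminus H$.

Over $x_0\in H$, the equation is $\gamma=-Au$, and $\partial E_k/\partial\gamma=I$. Fix a closed ball $B\subset\CC^d$ centered at zero. Near the compact set $\{(x_0,u,-Au):u\in B\}$, the solutions form the graph of a holomorphic map $\gamma(x,u)$ with $\gamma(x,0)=0$. For $x\notin H$ close to $x_0$, we have $P(q)=0$ and $\sigma(q)=\varphi(1+O(\varphi))\ne0$ on this graph. As $u$ runs over $B$, the point $q$ describes a connected subset of $\{P=0,\ \sigma\ne0\}$ containing $G(x)$. Hence $q\in V^\circ$, and the graph is an open subset of $Z_k(G)$. Since $B$ is arbitrary, $Z_k(G)$ is a manifold and $\pi$ is a submersion. It is connected because its dense open subset $(T\setminus H)\times V^\circ$ is connected.
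\end{proof}

\subsection{Passing from a compact set to the whole source}
\begin{proposition}\label{prop:extension}
Let $T$ be a connected open subset of a Stein manifold, and let $G:T\to V$ be holomorphic. Let $X$ be a Stein manifold, $L\subset X$ a compact $\OO(X)$-convex set, and $j:X\to T$ a continuous map which is holomorphic near $L$. Then $G\circ j$ is a uniform limit on $L$ of holomorphic maps $X\to V$.
\end{proposition}
\begin{proof}
We may assume that $G\not\equiv0$. A Stein manifold embeds in some $\CC^m$ as a holomorphic retract of an open set. After composing $G$ with the retraction, we may therefore assume that $T$ is a domain in $\CC^m$. We choose a chart with $\varphi=\sigma\circ G\not\equiv0$ and put
\[
 W_1=\CC^m\times V^\circ\times\CC^*,\qquad W_2=Z_2(G)\times\CC^*.
\]
By Lemma~\ref{lem:Z}, the formula
\[
 (\zeta,a)\longmapsto\bigl(\pi(\zeta),\ q(\zeta),\ \varphi(\pi(\zeta))\,a\bigr)
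\]
embeds the open subset $\{\varphi\circ\pi\ne0\}$ of $W_2$ as an open subset of $W_1$. We glue $W_1$ and $W_2$ along it and call the result $W$.

The last coordinate on $W_1$ and the function $(\varphi\circ\pi)a$ on $W_2$ define a holomorphic function on $W$ whose zero set is $W\setminus W_1$. If two points of $W$ do not lie in a common $W_i$, this function vanishes at exactly one of them. Thus $W$ is Hausdorff. It is a connected complex manifold, and the Oka manifold $W_1$ is the complement of a closed hypersurface in it. By Theorem~\ref{thm:ADGWX}(1), $W$ is Oka.

The projection $W_1\to V^\circ$ and the map $q$ on $W_2$ define a holomorphic map $\widetilde q:W\to V$. The zero section of $Z_2(G)$, together with $a=1$, defines a holomorphic map $\iota:T\to W$ with $\widetilde q\circ\iota=G$. By Theorem~\ref{thm:Oka}, we can approximate $\iota\circ j$ on $L$ by holomorphic maps $X\to W$. Their composites with $\widetilde q$ are the required maps.
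\end{proof}

\section{Moving a map by polynomial sprays}\label{sec:moving}
In this section the source is $X\times\CC^*$, where $X$ is a connected Stein manifold. We write $w$ for the coordinate on the second factor. We shall approximate certain holomorphic maps $X\times\CC^*\to V$ by maps which are meromorphic across $w=0$.

\subsection{The spray theorem}
\begin{definition}\label{def:polynomial}
A \emph{polynomial spray} is a holomorphic map $S:V_4\times\CC\to V$ which, for some chart, has the form
\[
 S(\xi,\tau)=\xi+\sigma(\xi)^3\,\tau R(\xi,\tau),
\]
where $R$ is a polynomial in $\tau$ whose coefficients are holomorphic maps $V_4\to\CC^N$.
\end{definition}

The rational curves on $Y$ enter through the next theorem. We postpone its proof to Section~\ref{sec:construction}.

\begin{theorem}\label{thm:sprays}
For every $\xi_0\in V_4\setminus\{0\}$, the velocities at $\xi_0$ of the polynomial sprays span $T_{\xi_0}V$.
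\end{theorem}

\begin{corollary}\label{cor:generators}
There are finitely many polynomial sprays whose velocities $\vartheta_1,\ldots,\vartheta_m$ span the tangent space at every point of $V_3\setminus\{0\}$. For each chart there is an integer $k\ge2$ such that all the fields $\sigma^k\partial_j$ are sections of the subsheaf $\mathcal M\subset\OO_{V_3}^N$ generated by the $\vartheta_i$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:sprays}, countably many velocities suffice to span the tangent spaces at all points of $V_4\setminus\{0\}$. The increasing sequence of coherent subsheaves of $\OO_{V_4}^N$ which they generate is stationary on the relatively compact set $V_3$, see \cite[Chapter~5, \S6]{GR}. This proves the first assertion. The class of $\partial_j$ in $\OO^N/\mathcal M$ is then supported at the vertex, where $\sigma$ vanishes. By R\"uckert's Nullstellensatz, a power of $\sigma$ annihilates it.
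\end{proof}

We fix these sprays and, for each chart, such an integer $k$.

\subsection{Inserting the poles}
\begin{notation}\label{nota:R}
We fix a smooth strictly plurisubharmonic exhaustion function on $X$. Let $D$ be one of its open sublevel sets, let $0<\delta<1$, and put
\[
 \Omega=D\times\{\delta<|w|<1/\delta\}.
\]
We denote by $\cR(\Omega)$ the set of holomorphic maps $\Omega\to V$ which, on each compact set $E\subset\Omega$, are uniform limits of quotients $G/\lambda$, where $G:X\times\CC\to V$ is holomorphic and $\lambda\in\CC[w]$ has no zero on $E$.
\end{notation}

The set $\cR(\Omega)$ is closed under locally uniform limits and under multiplication by constants.

\begin{proposition}\label{prop:poles}
Let $S$ be a polynomial spray, let $v\in\OO(\Omega)$, and let $g\in\cR(\Omega)$ satisfy $|g|<2$. Then $S(g,v)\in\cR(\Omega)$.
\end{proposition}
\begin{proof}
It suffices to approximate $S(g,v)$ on $E=L\times\{\delta'\le|w|\le1/\delta'\}$, where $L\subset D$ is a closed sublevel set and $\delta<\delta'<1$. The set $L$ is $\OO(X)$-convex. We choose radii
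\[
 \delta<r_1<r_2<\rho<\delta'
\]
and put $\Lambda=\{r_1\le|w|\le1/r_1\}$. Since $S$ is continuous, we may replace $g$ and $v$ by approximations. Thus we assume that $g=G/\lambda$ as in Notation~\ref{nota:R}, that $\lambda$ has no zero on $\Lambda$, and that $|g|<2$ on $L\times\Lambda$. By the Oka--Weil theorem, we may also assume that $v\in\OO(X\times\CC^*)$.

\emph{An auxiliary parameter.}
For a constant $C>0$, the function
\[
 m(x)=\max\Bigl\{\tfrac12\max_{w\in\Lambda}|g(x,w)|,\ \
 \tfrac1C\max_{w\in\Lambda}|v(x,w)|,\ \
 \tfrac1C\max_{|w|\le1/r_1}|G(x,w)|\Bigr\}
\]
is continuous on $X$. We take $C$ so large that $m<1$ on $L$. The set
\[
 T=\{(x,\mu)\in X\times\CC:|\mu|\,m(x)<1\}
\]
is open and connected, and it contains $X\times\{0\}$ and $L\times\{1\}$. On $T\times\Lambda$ we have $|\mu g|<2$ and $|\mu v|<C$, and on $T\times\{|w|\le1/r_1\}$ we have $|\mu G|<C$. We are interested in $\mu=1$. The other values of $\mu$ will supply the continuous map required in Proposition~\ref{prop:extension}.

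\emph{Gluing.}
We put
\[
 \tau_n=\mu\,v(x,w)\,\frac{w^n}{w^n+\rho^n}.
\]
As $n\to\infty$, this function tends uniformly to zero for $r_1<|w|<r_2$, and to $\mu v$ for $\delta'\le|w|\le1/\delta'$. We use the chart associated with $S$. For $|\xi|<3$ and small $\tau$, Lemma~\ref{lem:chart}(2) gives $S(\xi,\tau)=e(\xi,\tau R_y(\xi,\tau))$. For small $a\in\CC^d$ and $w\in\Lambda$, write
\[
 \xi_a=e(\mu g,\lambda^{3l-1}a),\qquad \kappa_a=\kappa(\mu g,\lambda^{3l-1}a).
\]
By Lemma~\ref{lem:chart}(3), for $r_1<|w|<r_2$ and large $n$,
\begin{equation}\label{eq:gluing}
 \lambda\,S(\xi_a,\tau_n)=e(\mu G,\,a+c_n),\qquad
 c_n=\lambda^{1-3l}\kappa_a^3\,\tau_nR_y(\xi_a,\tau_n).
\end{equation}
The maps $c_n(x,\mu,w,a)$ tend to zero uniformly, with $a$ in a fixed ball. We apply Lemma~\ref{lem:splitting} in the variable $\zeta=1/w$. It gives holomorphic maps $a_n$ on $T\times\{|w|>r_1\}$ and $b_n$ on $T\times\{|w|<r_2\}$, both tending uniformly to zero, with $b_n=a_n+c_n(\cdot,a_n)$ on the overlap. By \eqref{eq:gluing}, the maps
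\[
 \lambda\,S(\xi_{a_n},\tau_n)\quad(r_1<|w|<1/r_1),\qquad
 e(\mu G,b_n)\quad(|w|<r_2)
\]
agree there. Let $\nu$ be the degree of $S$ in $\tau$. After multiplication by $(w^n+\rho^n)^\nu$, these maps define a holomorphic map
\[
 G_n:T\times\{|w|<1/r_1\}\longrightarrow V.
\]
The polynomial $\lambda_n=(w^n+\rho^n)^\nu\lambda$ has no zero on $E$, and
\begin{equation}\label{eq:limit}
 G_n(x,1,w)/\lambda_n(w)\longrightarrow S(g,v)\qquad\text{uniformly on }E.
\end{equation}

\emph{Extending to $X\times\CC$.}
Let $\psi:X\to[0,1]$ be continuous, equal to one near $L$, and supported in $\{m<1\}$. Let $\varpi$ be the radial retraction of $\CC$ onto $\{|w|\le1/\rho\}$. Then
\[
 j(x,w)=(x,\psi(x),\varpi(w))
\]
is a continuous map from $X\times\CC$ to the domain of $G_n$. Near the holomorphically convex set $L\times\{|w|\le1/\delta'\}$ it equals $(x,1,w)$. By Proposition~\ref{prop:extension}, for each large $n$ the map $G_n(x,1,w)$ is a uniform limit on this set of holomorphic maps $X\times\CC\to V$. Together with \eqref{eq:limit}, this proves the proposition.
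\end{proof}

\subsection{Following a homotopy}
\begin{corollary}\label{cor:homotopy}
Let $G:X\to V$ be holomorphic. Fix a chart with $\sigma\circ G\not\equiv0$ and its integer $k$, and regard $G$ as a map on $X\times\CC^*\times\CC$, with variables $(x,w,t)$. Let $s$ be a holomorphic section of $Z_k(G)$ which is zero for $t=0$, and put $\Phi=q\circ s$. Then $\Phi|_{t=1}\in\cR(\Omega)$ for every $\Omega$ as in Notation~\ref{nota:R}.
\end{corollary}
\begin{proof}
Let $U$ be a relatively compact Stein neighborhood of $\overline\Omega\times[0,1]$. We choose $\epsilon>0$ such that $\Phi'=\epsilon\Phi$ satisfies $|\Phi'|<1$ on $U$. We claim that $\partial_t\Phi'$ is locally a combination of the maps $\vartheta_i(\Phi')$ with holomorphic coefficients.

Where $\varphi=\sigma\circ G$ is nonzero, $\Phi'$ takes values in $V^\circ$, and the claim holds because the $\vartheta_i$ span the tangent bundle. Near a zero of $\varphi$, the function $\sigma(\Phi')$ is $\varphi$ times a unit. Since $G$ does not depend on $t$, the definition of $q$ gives
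\[
 (\partial_t\Phi')_y=\sigma(\Phi')^{k+1}u'
\]
with $u'$ holomorphic. Consequently
\[
 \partial_t\Phi'=\sum_{j=1}^du'_j\cdot(\sigma^k\partial_j)(\Phi').
\]
Indeed, on the dense set $\varphi\ne0$ both sides are tangent to $V$ and have the same $y$-component. The claim now follows from Corollary~\ref{cor:generators}.

By Cartan's Theorem~B, $\partial_t\Phi'=\sum v_i\vartheta_i(\Phi')$ with $v_i\in\OO(U)$. We apply Lemma~\ref{lem:Euler} on $\overline\Omega$. The initial map $\epsilon G$ belongs to $\cR(\Omega)$. For large $n$ all the intermediate maps have norm less than two, so they belong to $\cR(\Omega)$ by Proposition~\ref{prop:poles}. Hence the limit $\epsilon\Phi|_{t=1}$ belongs to $\cR(\Omega)$.
\end{proof}

\section{Approximation on a meromorphically convex set}\label{sec:approximation}
We fix a connected Stein manifold $X$ and a meromorphically convex compact set $K\subset X$. To use Section~\ref{sec:moving}, we place $K$ in $X\times\CC^*$ as the graph of a function.

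\subsection{Removing one hypersurface}
\begin{lemma}\label{lem:hull}
For every open neighborhood $U$ of $K$ there is $h\in\OO(X)$, without zeros on $K$, such that the holomorphically convex hull $K_h$ of $K$ in the Stein manifold $X\setminus\{h=0\}$ is contained in $U$. In particular, $K$ has a basis of Stein neighborhoods.
\end{lemma}
\begin{proof}
Let $\widehat K$ be the $\OO(X)$-hull of $K$. The compact set $\widehat K\setminus U$ is covered by finitely many sets $\{|h_i|<\min_K|h_i|\}$, where $h_i\in\OO(X)$ has no zero on $K$. We take $h=\prod h_i$. Each $1/h_i$ is holomorphic on $X\setminus\{h=0\}$, so $K_h\subset\widehat K$ avoids all these sets. The last assertion holds because $K_h$ has a basis of Stein neighborhoods.
\end{proof}

\subsection{Maps to the punctured cone}
\begin{notation}
Consider the quotients $G/\lambda$, where $G:X\to V$ and $\lambda:X\to\CC$ are holomorphic and neither vanishes at a point of $K$. We let $\cA$ be the closure of the set of their restrictions in the space of continuous maps $K\to V^\circ$.
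\end{notation}

\begin{lemma}\label{lem:step}
Fix a chart and its integer $k$, and let $r,\eta$ be as in Lemma~\ref{lem:chart}. Let $g\in\cA$, and let $u$ be a holomorphic map from a neighborhood of $K$ to $\CC^d$. If $|g|<r$ and $|\sigma(g)^{k-2}u|<\eta$ on $K$, then $e(g,\sigma(g)^{k-2}u)\in\cA$.
\end{lemma}
\begin{proof}
By continuity, we may assume that $g=G/\lambda$. If $\varphi=\sigma\circ G$ is identically zero, the map in question is $g$. Suppose that $\varphi\not\equiv0$. There are a neighborhood $U$ of $K$ and a disc $\Delta$ of radius greater than one, centered at zero, such that $\lambda$ has no zero on $U$ and
\[
 \Phi_0(x,t)=\lambda\,e\bigl(g,t\sigma(g)^{k-2}u\bigr)
\]
is a holomorphic map $U\times\Delta\to V^\circ$. We have $\varphi=\lambda^l\sigma(g)$, and $\gamma(\xi,0)=0$ in Lemma~\ref{lem:chart}. Hence
\[
 \Phi_0=G+(\varphi^{k+1}u',\varphi^k\gamma')
\]
with holomorphic maps $u',\gamma'$ vanishing at $t=0$. The equation $E_k(G,u',\gamma')=0$ holds where $\varphi\ne0$ by \eqref{eq:Taylor}, and everywhere by continuity. We regard $G$ as a map on $X\times\CC^*\times\CC$. Then $s_0=(u',\gamma')$ is a holomorphic section of $Z_k(G)$ over $U\times\CC^*\times\Delta$, independent of $w$.

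We choose $h$ for $U$ as in Lemma~\ref{lem:hull}. The graph of $h$ over $X\setminus\{h=0\}$ is a closed submanifold of $X\times\CC^*$. Therefore
\[
 L=\{(x,h(x),t):x\in K_h,\ |t|\le1\}
\]
is holomorphically convex in $X\times\CC^*\times\CC$. Let $\psi:U\times\Delta\to[0,1]$ be continuous, compactly supported, and equal to one near $K_h\times\{|t|\le1\}$. The section $s_0(x,\psi(x,t)t)$ extends by zero to a global continuous section of $Z_k(G)$. It is holomorphic near $L$ and zero for $t=0$. By Lemma~\ref{lem:Z} and Theorem~\ref{thm:Oka}, there is a global holomorphic section $s$, zero for $t=0$, such that $\Phi=q\circ s$ is arbitrarily close to $\Phi_0$ on $L$.

By Corollary~\ref{cor:homotopy}, on the graph of $h$ over $K$ the map $\Phi|_{t=1}$ is a uniform limit of quotients $G'(x,w)/\lambda'(w)$ as in Notation~\ref{nota:R}. Thus the quotients
\[
 \frac{G'(x,h(x))}{\lambda'(h(x))\,\lambda(x)}
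\]
approximate $\Phi_0(x,1)/\lambda(x)$ on $K$. This map has no zero on $K$, so neither do its close approximations.
\end{proof}

\begin{proposition}\label{prop:cone}
Let $G:X\to V$ be holomorphic, and let $U$ be a Stein neighborhood of $K$ on which $G$ has no zero. If a holomorphic map $g:U\to V^\circ$ is homotopic to $G|_U$ in $V^\circ$, then $g|_K\in\cA$.
\end{proposition}
\begin{proof}
A homotopy extends to a continuous map $U\times\CC\to V^\circ$. Since $V^\circ$ is Oka, Theorem~\ref{thm:Oka}, with interpolation on $U\times\{0,1\}$, gives a holomorphic map $\Phi:U\times\CC\to V^\circ$ with $\Phi(\cdot,0)=G$ and $\Phi(\cdot,1)=g$.

We take finitely many charts for which the sets $\{\sigma\ne0\}$ cover $V^\circ$. For each of them we consider the local sprays
\[
 (\xi,\tau)\longmapsto e\bigl(\xi,\tau\sigma(\xi)^{k-2}\varepsilon_j\bigr),\qquad1\le j\le d.
\]
Their velocities are the fields $\sigma^k\partial_j$, which together span the tangent bundle of $V^\circ$. By Cartan's Theorem~B, $\partial_t\Phi$ is a combination of these velocities with coefficients in $\OO(U\times\CC)$. We apply Lemma~\ref{lem:Euler} on $K$. The initial map lies in $\cA$, and for large $n$ every substitution satisfies the hypotheses of Lemma~\ref{lem:step}. Thus $g|_K$ is a uniform limit of elements of $\cA$.
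\end{proof}

\subsection{Returning to the projective manifold}\label{ss:proof}
Recall that a meromorphic map from $X$ to a projective space is given by holomorphic sections of a line bundle on $X$ whose common zero set is the indeterminacy locus. This set has codimension at least two.

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem~\ref{thm:main}]
Let $f$ and $F$ be as in \eqref{eq:H}. We embed $Y$ in a projective space and represent $F$ by sections of a line bundle $\mathcal L$. Since $X$ is Stein, finitely many sections generate $\mathcal L^{-1}$. They define a holomorphic map $\chi:X\to\PP^n$, with $n\ge1$ and $\chi^*\OO(1)\simeq\mathcal L^{-1}$. The product $Y\times\PP^n$ is rationally connected, the maps $(f,\chi)$ and $(F,\chi)$ are homotopic on $K$, and it suffices to approximate $(f,\chi)$.

For large $m$, the embedding of $Y\times\PP^n$ by $\OO(m,m)$ satisfies the convention of Section~\ref{sec:cone}. In this embedding $(F,\chi)$ is given by sections of the trivial bundle. After replacing $Y$ by the product, we may therefore assume that $F=[G]$, where $G:X\to V$ is holomorphic and has no zero on $K$.

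Since $Y$ is a Euclidean neighborhood retract, $F$ and $f$ are homotopic on a neighborhood $U$ of $K$. By Lemma~\ref{lem:hull}, we may take $U$ Stein and disjoint from the zeros of $G$. We lift the homotopy to the $\CC^*$-bundle $V^\circ\to Y$, starting at $G|_U$. It ends at a continuous lift of $f$, which by Theorem~\ref{thm:Oka} is homotopic to a holomorphic lift $g$. By Proposition~\ref{prop:cone}, $g|_K$ is a uniform limit of quotients $G_i/\lambda_i$, where $G_i:X\to V$ has no zero on $K$. The meromorphic maps $[G_i]$ are regular on $K$ and converge to $f$ there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $Y$ is Oka, a continuous map $X\to Y$ is homotopic to a holomorphic one. Thus the hypothesis of (1) implies \eqref{eq:H}.

For (2), recall that a rationally connected projective manifold is simply connected and satisfies $H^2(Y,\OO_Y)=0$, see \cite[Corollary~4.18]{Deb}. Hence the classes of very ample line bundles generate $H^2(Y,\ZZ)$. The pullback of such a bundle under a meromorphic map extends to $X$. The cohomological condition therefore follows from \eqref{eq:H}.

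Conversely, suppose that the condition holds. The group $H^2(Y,\ZZ)$ is free of finite rank, so $f^*$ lifts to a homomorphism $\alpha:H^2(Y,\ZZ)\to H^2(X,\ZZ)$. By Lemma~\ref{lem:hull}, $\alpha$ and $f^*$ agree on some Stein neighborhood $U$ of $K$. Both $X$ and $U$ have the homotopy type of CW complexes of dimension at most two. Homotopy classes of maps from such a complex $T$ to $Y$ correspond bijectively to the elements of
\[
 H^2(T,\pi_2(Y))=\Hom\bigl(H^2(Y,\ZZ),H^2(T,\ZZ)\bigr),
\]
where we use that $\pi_2(Y)=H_2(Y,\ZZ)$ is free. Thus $\alpha$ is induced by a continuous map $X\to Y$ whose restriction to $U$ is homotopic to $f$. As in (1), this implies \eqref{eq:H}.
\end{proof}

\section{Constructing the polynomial sprays}\label{sec:construction}
We now prove Theorem~\ref{thm:sprays}. From the preceding sections we use only Lemmas~\ref{lem:chart} and~\ref{lem:splitting}. Deformation theory provides rational curves through a variable point $\xi$, but they depend on the choice of a root $\theta$ of a polynomial $p(\xi,\theta)$. We attach the curve corresponding to $\theta$ at the point $\tau=\theta$ of an auxiliary projective line, for all roots at once. Two gluings then give a single rational curve depending holomorphically on $\xi$.

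\subsection{A multivalued family of curves}
\begin{lemma}\label{lem:multivalued}
Let $\xi_0\in V^\circ$. The space $T_{\xi_0}V$ is spanned by $\xi_0$ and by the vectors $v$ with the following property. There are a polynomial $p(\xi,\theta)$, monic in $\theta$, a simple root $\theta_0$ of $p(\xi_0,\cdot)$, and a polynomial map $B(\xi,\theta,\omega)$ to $\CC^N$ such that $B(\xi_0,\theta_0,0)=v$ and
\begin{equation}\label{eq:multivalued}
 \xi+\omega B(\xi,\theta,\omega)\in V\qquad\text{whenever }\xi\in V,\ p(\xi,\theta)=0,\ \omega\in\CC.
\end{equation}
\end{lemma}
\begin{proof}
There is a morphism $\phi:\PP^1\to Y$ with $\phi(0)=[\xi_0]$ and $\phi^*T_Y$ ample \cite[Theorem~IV.3.9]{Kol}. Since $H^1(\phi^*T_Y(-2))=0$, the first jet of $\phi$ at zero can be deformed arbitrarily \cite[Section~II.3]{Kol}. Hence the derivatives at zero of such morphisms span $T_{[\xi_0]}Y$.

We fix one of them and represent it by polynomials $\widetilde\phi:\CC\to V$ without a common zero, with $\widetilde\phi(0)=\xi_0$. We show that $v=\widetilde\phi'(0)$ has the required property. The representatives of morphisms of a given degree form a $\CC^*$-bundle over the scheme of these morphisms. Its evaluation at zero, with values in $V^\circ$, is smooth at $\widetilde\phi$, because $H^1(\phi^*T_Y(-1))=0$. It therefore has a section through $\widetilde\phi$ over an \'etale neighborhood of $\xi_0$.

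By the local structure of \'etale morphisms \cite[Tag~00UE]{Stacks}, we may take this neighborhood to be
\[
 \{(\xi,\theta)\in V\times\CC:p(\xi,\theta)=0,\ g(\xi,\theta)\ne0\},
\]
where $p$ is monic in $\theta$ and $\partial p/\partial\theta$ has no zero on this set. We denote its base point by $(\xi_0,\theta_0)$ and normalize the polynomial $g$ by $g(\xi_0,\theta_0)=1$. The section has the form $\xi+\sum_{i\ge1}c_i\omega^i$, with finitely many coefficients $c_i$ regular on the neighborhood. We replace $\omega$ by $g^m\omega$. For large $m$, the new coefficients are restrictions of polynomials divisible by $g$. They define $B$. Condition~\eqref{eq:multivalued} also holds where $g=0$, since $B$ vanishes there.
\end{proof}

\begin{notation}\label{nota:data}
We fix $\xi_0\in V_4\setminus\{0\}$, a chart with $\sigma(\xi_0)\ne0$, and data $v,p,\theta_0,B$ as in Lemma~\ref{lem:multivalued}. Put
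\[
 J(\xi,\tau)=\frac{\partial p}{\partial\tau}(\xi,\tau),\qquad
 p_0(\tau)=\frac{p(\xi_0,\tau)}{\tau-\theta_0},\qquad m=1+\deg_\omega B.
\]
We choose $0<\rho_1<\rho_2$ such that all roots of $p(\xi,\cdot)$ lie in $|\tau|<\rho_1$ whenever $|\xi|\le5$. When no arguments are shown, $p$ and $J$ are evaluated at $(\xi,\tau)$.
\end{notation}

\subsection{Attaching the curves to a disc}
In the next lemma the roots of $p$ may collide. The powers of $J$ in its proof make the construction uniform near such points.

\begin{lemma}\label{lem:disc}
For sufficiently small $t_0>0$ there is a holomorphic map
\[
 \Psi:\{(\xi,\tau,t):\xi\in V_5,\ |\tau|<\rho_2,\ |t|<t_0,\ p(\xi,\tau)\ne0\}\longrightarrow V
\]
such that $p^m\Psi$ is bounded. For $\rho_1<|\tau|<\rho_2$ it has the form $\Psi=e(\xi,\beta)$, where $\beta$ is holomorphic and, uniformly,
\begin{equation}\label{eq:beta}
 \beta(\xi,\tau,t)=t\,\frac{p_0(\tau)J^4}{p}\,B_y(\xi,\tau,0)+O(t^2).
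\end{equation}
\end{lemma}
\begin{proof}
\emph{Following a root.}
For small $a\in\CC^d$ we put $\xi'=e(\xi,J^2a)$. The difference $\xi'-\xi$ is the product of $J^2$ and a holomorphic map vanishing at $a=0$. Hence
\[
 p(\xi',\tau+J\nu)=p+J^2\bigl(\nu+Q(\xi,\tau,a,\nu)\bigr),
\]
where $Q$ is holomorphic and $Q(\xi,\tau,0,\nu)=O(\nu^2)$. Let $\zeta$ be a new variable. By the implicit function theorem, the equation $\nu+Q=-\zeta$ has a bounded holomorphic solution $\nu(\xi,\tau,\zeta,a)$ vanishing at $\zeta=a=0$. It is defined for $\xi\in V_5$, $|\tau|<\rho_2$, $|\zeta|<r_2$, and $|a|<\eta$, with suitable $r_2,\eta>0$. For $\theta=\tau+J\nu$ we have
\begin{equation}\label{eq:root}
 p(\xi',\theta)=p-\zeta J^2.
\end{equation}
We decrease $r_2$ so that $|p|>r_2|J|^2$ for $\xi\in V_5$ and $\rho_1\le|\tau|\le\rho_2$, and put $r_1=r_2/2$.

\emph{Gluing in the variable $\zeta$.}
We put
\[
 \omega=\frac{t\,p_0(\tau)\,\sigma(\xi)^3J^2}{\zeta},\qquad
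 \Psi_1=\xi'+\omega B(\xi',\theta,\omega),\qquad
 c=\frac{t\,p_0(\tau)}{\zeta}\,B_y(\xi',\theta,\omega).
\]
On $r_1<|\zeta|<r_2$ we have $c=O(t)$. For small $t_0$, Lemma~\ref{lem:splitting} applies with parameters $(\xi,\tau,t)$. We obtain $a=-c^+$ on $|\zeta|<r_2$ and $b=c^-$ on $r_1<|\zeta|\le\infty$, both of size $O(t)$. We substitute this $a$ in the preceding formulas. On the annulus,
\begin{equation}\label{eq:Psi1}
 \Psi_1=\xi+\bigl(\sigma(\xi)^3J^2b,\ \sigma(\xi)^2\gamma'\bigr),\qquad\gamma'=O(t).
\end{equation}
Moreover, $c=t\,p_0(\tau)\zeta^{-1}B_y(\xi,\theta|_{a=0},0)+O(t^2)$. The function $\theta|_{a=0}$ is holomorphic on $|\zeta|<r_2$ and equals $\tau$ at $\zeta=0$. Taking negative Laurent parts, we find
\begin{equation}\label{eq:b}
 b=\frac{t\,p_0(\tau)}{\zeta}\,B_y(\xi,\tau,0)+O(t^2).
\end{equation}

\emph{Eliminating $\zeta$.}
On the set $p\ne0$, the formula $\zeta=p/J^2$ defines a holomorphic map to $\PP^1\setminus\{0\}$. We make this substitution. Where $|\zeta|<r_2$, equations~\eqref{eq:root} and~\eqref{eq:multivalued} show that $\Psi_1\in V$. Where $r_1<|\zeta|<r_2$, equation~\eqref{eq:Psi1} and Lemma~\ref{lem:chart}(2) then give $\Psi_1=e(\xi,J^2b)$. We can therefore define
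\[
 \Psi=\Psi_1\quad(|\zeta|<r_2),\qquad\Psi=e(\xi,J^2b)\quad(|\zeta|>r_1).
\]
In the first region $\xi'$ and $\theta$ are bounded and $\omega=t\,p_0\sigma^3J^4/p$. In the second region $\Psi$ is bounded. Hence $p^m\Psi$ is bounded. The second region contains the set $\rho_1<|\tau|<\rho_2$, and \eqref{eq:b} gives \eqref{eq:beta} for $\beta=J^2b$.
\end{proof}

\subsection{Closing the disc to a projective line}
\begin{proof}[Proof of Theorem~\ref{thm:sprays}]
We keep Notation~\ref{nota:data}.

\emph{Gluing in the variable $\tau$.}
For $\xi\in V_4$, $\rho_1<|\tau|<\rho_2$, and small $a,t$, Lemmas~\ref{lem:disc} and~\ref{lem:chart}(3) give
\[
 \Psi\bigl(e(\xi,a),\tau,t\bigr)=e(\xi,a+c),\qquad
 c=\kappa(\xi,a)^3\beta\bigl(e(\xi,a),\tau,t\bigr)=O(t).
\]
We apply Lemma~\ref{lem:splitting} in the variable $\tau$, with parameters $(\xi,t)$. With the resulting maps $a,b=O(t)$, the formulas
\[
 \Gamma=\Psi\bigl(e(\xi,a),\tau,t\bigr)\quad(|\tau|<\rho_2),\qquad
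 \Gamma=e(\xi,b)\quad(\rho_1<|\tau|\le\infty)
\]
agree on the overlap. For each small $t$ they define a holomorphic map $\Gamma(\xi,\tau)$ to $V$. Its domain is the complement in $V_4\times\PP^1$ of the zero set of
\[
 \widetilde p(\xi,\tau)=p\bigl(e(\xi,a(\xi,t,\tau)),\tau\bigr),\qquad|\tau|<\rho_2.
\]
All these zeros lie in $|\tau|<\rho_1$, and $\Gamma(\xi,\infty)=\xi$.

\emph{Computing the velocity.}
We have $\kappa(\xi_0,0)=1$. By \eqref{eq:beta} and the definition of $p_0$, at $\xi=\xi_0$,
\[
 c=t\,\frac{J(\xi_0,\tau)^4B_y(\xi_0,\tau,0)}{\tau-\theta_0}+O(t^2),\qquad
 b=c^-=t\,\frac{J(\xi_0,\theta_0)^4\,v_y}{\tau-\theta_0}+O(t^2).
\]
A tangent vector at $\xi_0$ is determined by its $y$-component. Therefore
\begin{equation}\label{eq:velocity}
 \frac{\partial}{\partial\tau}\Gamma(\xi_0,1/\tau)\Big|_{\tau=0}
 =t\,\sigma(\xi_0)^3J(\xi_0,\theta_0)^4\,v+O(t^2).
\end{equation}
Here $J(\xi_0,\theta_0)\ne0$, since $\theta_0$ is a simple root.

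\emph{Clearing the denominator.}
We fix a small $t\ne0$. Let $\Pi(\xi,\tau)$ be the monic polynomial in $\tau$ whose roots are the zeros of $\widetilde p(\xi,\cdot)$, with multiplicities. The power sums of these zeros are integrals over a circle in $\rho_1<|\tau|<\rho_2$. Hence $\Pi$ has constant degree, and its coefficients are holomorphic on $V_4$. By the maximum principle in $\tau$, the quotient $\Pi/\widetilde p$ is locally bounded. By Lemma~\ref{lem:disc}, so is $\Pi^m\Gamma$. Since $V$ is normal, $\Pi^m\Gamma$ extends to a holomorphic map $V_4\times\CC\to V$.

Put $n=m\deg\Pi$. The map $\Gamma$ is holomorphic at $\tau=\infty$ with value $\xi$. Thus $\Pi^m\Gamma$ is a polynomial in $\tau$ of degree at most $n$, in which $\tau^n$ has coefficient $\xi$. Consequently
\[
 S_0(\xi,\tau)=\tau^n(\Pi^m\Gamma)(\xi,1/\tau)
\]
is polynomial in $\tau$, takes values in $V$, and satisfies $S_0(\xi,0)=\xi$. The map $S(\xi,\tau)=S_0(\xi,\sigma(\xi)^3\tau)$ is a polynomial spray. Modulo $\CC\xi_0$, its velocity at $\xi_0$ is $\sigma(\xi_0)^3$ times the vector \eqref{eq:velocity}.

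We carry out this construction for vectors $v$ from Lemma~\ref{lem:multivalued} forming a basis of $T_{\xi_0}V/\CC\xi_0$. For small $t\ne0$, the resulting velocities still form a basis of this quotient. The polynomial spray $(1+\sigma(\xi)^3\tau)\xi$ supplies the remaining direction.
\end{proof}

\section{Necessity of rational connectedness}\label{sec:converse}
If $Y$ is not rationally connected, the Jacobians of meromorphic maps to its rational quotient satisfy a mean value inequality. We choose a map on $K_n$ which violates it.

\begin{proposition}\label{prop:converse}
Assertion (3) of Theorem~\ref{thm:main} implies that $Y$ is rationally connected.
\end{proposition}
\begin{proof}
Suppose that $Y$ is not rationally connected. Let $\pi:Y\dashrightarrow M$ be its maximal rationally connected fibration, with $M$ a projective manifold of dimension $n\ge1$. The manifold $M$ is not uniruled \cite[Corollary~1.4]{GHS}, so its canonical bundle is pseudoeffective \cite[Corollary~0.3]{BDPP}. We fix a singular Hermitian metric on this bundle with nonnegative curvature current. In local coordinates $\zeta$ we write $|d\zeta_1\wedge\cdots\wedge d\zeta_n|^2=\exp(-\phi)$, where $\phi$ is plurisubharmonic and locally integrable. For a holomorphic map $g$ of generic rank $n$ from a domain in $\CC^n$ to $M$, the function
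\[
 u_g=\phi\circ g+\log|\det g'|^2
\]
does not depend on the coordinates and is plurisubharmonic.

\emph{The inequality.}
Write $z=(z_1,z')$. Let $\chi$ be a smooth probability density on $\CC^n$, invariant under rotations of $z_1$, with compact support in $\{1<|z_1|<\sqrt2\}\cap\operatorname{int}K_n$. We put
\[
 I(u)=\int\bigl(u(\sqrt2z_1,z')-u(z_1,z')\bigr)\chi(z)\,dV(z).
\]
Suppose that $g:\CC^n\dashrightarrow M$ is meromorphic and of generic rank $n$. Its indeterminacy locus has codimension at least two, so $u_g$ extends to a plurisubharmonic function on $\CC^n$. Circular means of subharmonic functions are nondecreasing in the radius. Hence $I(u_g)\ge0$.

\emph{A map violating the inequality.}
Near a general point, $\pi$ is a holomorphic submersion. Thus it has a holomorphic section $s$ over a coordinate polydisc in $M$ centered at zero, with image in the domain of $\pi$. For small $\epsilon>0$, the map
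\[
 g_0(z)=(\epsilon/z_1,\ \epsilon z')
\]
embeds a neighborhood of $K_n$ in this polydisc. The map $f=s\circ g_0$ is holomorphic and null-homotopic. We have
\[
 u_{g_0}=\phi(\epsilon/z_1,\epsilon z')-4\log|z_1|+\mathrm{const}.
\]
The circular means of the first term are nonincreasing in $|z_1|$. Therefore $I(u_{g_0})\le-2\log2$.

\emph{Passing to the limit.}
By (3), there are meromorphic maps $F_i:\CC^n\dashrightarrow Y$, regular on $K_n$, which converge to $f$ uniformly on $K_n$. For large $i$, the composites $g_i=\pi\circ F_i$ are meromorphic on $\CC^n$ and regular on $K_n$. They converge to $g_0$, with their derivatives, on compact subsets of $\operatorname{int}K_n$. On each such subset they are eventually injective, with Jacobians bounded away from zero. Approximating $\phi$ in $L^1_{\mathrm{loc}}$ by continuous functions and changing variables, we obtain $u_{g_i}\to u_{g_0}$ in $L^1_{\mathrm{loc}}(\operatorname{int}K_n)$. Hence
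\[
 0\le\lim_iI(u_{g_i})=I(u_{g_0})<0.
\]
This contradiction proves the proposition, and with it Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADGWX} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, and S.-Y.~Xie, \emph{Local characterizations of Oka manifolds}, arXiv:2610.10475.

\bibitem{BW} O.~Benoist and O.~Wittenberg, \emph{The tight approximation property}, J. Reine Angew. Math. \textbf{776} (2021), 151--200.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{Deb} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem{DGX} Y.-H.~Du, B.~Guo, and S.-Y.~Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

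\bibitem{ForStrat} F.~Forstneri\v c, \emph{The Oka principle for sections of stratified fiber bundles}, Pure Appl. Math. Q. \textbf{6} (2010), 843--874.

\bibitem{For} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem{Gou} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{GR} H.~Grauert and R.~Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.

\bibitem{Gro} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

\bibitem{Hir} A.~Hirschowitz, \emph{Sur l'approximation des hypersurfaces}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{25} (1971), 47--58.

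\bibitem{KZ} S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KolLocal} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999), 357--367.

\bibitem{KM} Y.~Kusakabe and T.~Miyazaki, \emph{Meromorphic approximation of holomorphic maps into algebraically elliptic projective varieties}, arXiv:2610.32384.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem{Tou} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}
\end{document}
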